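\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\PP}{\mathsf{P}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\ve}{\varepsilon}
\newcommand{\Car}{\mathrm{Car}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\div}{\operatorname{div}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{Global smooth solutions of the Landau--Lifshitz--Gilbert equation for arbitrary initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Cauchy problem for the Landau--Lifshitz--Gilbert equation on $\R^N$, for any $N\geq1$ and any positive damping, in the scale-invariant class that contains its self-similar solutions. We prove that every measurable map into the sphere is the initial value of a global solution that is smooth and has finite energy at all positive times. No smallness or regularity of the datum is assumed, and $\sup_t\sqrt t\,\|\nabla m(t)\|_{L^\infty}$ can be made arbitrarily small.

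In this class uniqueness fails for every datum: the solutions issued from any one datum approximate all regular solutions at positive times. The failure is sharp. If $\sqrt t\,\|\nabla m(t)\|_{L^\infty}$ is required to lie in $L^q(dt/t)$, there is at most one solution for $q=2$, and there are always infinitely many for $q>2$. For the harmonic map heat flow, the existence and approximation results hold for every closed connected target.
\end{abstract}

\tableofcontents

\section{Introduction and statement of results}

This paper deals with the Landau--Lifshitz--Gilbert equation
\begin{equation}\label{LLG}
\partial_t m=\beta\, m\times\Delta m-\alpha\, m\times(m\times\Delta m),\qquad x\in\R^N,\quad t>0,\tag{LLG}
\end{equation}
which governs the magnetization $m(x,t)\in\S^2$ of an isotropic ferromagnet. The coefficient $\beta\geq0$ measures precession and $\alpha$ is the Gilbert damping. After a change of time unit, $\alpha^2+\beta^2=1$. We assume throughout that $\alpha\in(0,1]$. The endpoint $\alpha=1$ is the harmonic map heat flow $\partial_tm=\Delta m+|\nabla m|^2m$. We refer to \cite{dL} for a survey.

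For $N=1$, Guti\'errez and de Laire \cite{GdL15} analysed a family $m_{c_0,\alpha}$ of self-similar solutions, for which
\[
|\partial_xm_{c_0,\alpha}(x,t)|=\frac{c_0}{\sqrt t}\,e^{-\alpha x^2/(4t)},\qquad c_0>0.
\]
These solutions start from a step function and are smooth, with finite energy, for $t>0$. That paper asks for a Cauchy theory covering data of infinite energy. It also gives numerical evidence that the problem with step data is ill-posed.

The natural setting for both issues was introduced by Koch and Tataru \cite{KT} for the Navier--Stokes equations. For a function $f$ on $\R^N\times(0,T)$, with $T\leq\infty$, and for $2\leq q\leq\infty$, set
\begin{align*}
[f]_q&=\big\|\sqrt t\,\|\nabla f(t)\|_{L^\infty}\big\|_{L^q((0,T),\,dt/t)},\\
[f]_{\Car}&=\sup_D\Big(\frac1{r^N}\int_0^{\min(r^2,T)}\!\!\int_D|\nabla f|^2\,dx\,dt\Big)^{1/2}.
\end{align*}
Here $D$ is a cube of side $r$; all our cubes have sides parallel to the axes. These seminorms are invariant under parabolic scaling. The space $X$ consists of the bounded maps with $[m]_\infty+[m]_{\Car}<\infty$, and it contains every $m_{c_0,\alpha}$.

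The known existence results in $X$ for general data are perturbative. For $\alpha=1$, Koch and Lamm \cite{KL} treated data that are uniformly close to a point, and Wang \cite{Wang} treated data with small BMO seminorm. For $\alpha\in(0,1]$, Melcher \cite{Melcher} and Lin, Lai and Wang \cite{LLW} assumed that the gradient is small in a critical Lebesgue or Morrey space. The closest result to ours is that of Guti\'errez and de Laire \cite{GdL19}. They showed that a datum which omits a neighbourhood of some point of $\S^2$, and has small BMO seminorm, generates a global smooth solution in $X$. This solution is unique among those obeying similar restrictions. They also showed that a step of angle in $(0,\pi)$ admits any prescribed finite number of self-similar solutions once $\alpha$ is close enough to $1$.

For large data of finite energy there are global weak solutions \cite{CS,AS}, which need not be unique \cite{Coron,AS}. Classical solutions can blow up when $N\geq2$ \cite{CDY,DW,WZZ}. For $\alpha=1$, weak self-similar solutions with large homogeneous data were constructed in \cite{DL}. This leaves two basic questions.
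\begin{itemize}
\item[Q1:] Which initial data admit a solution in $X$, or any solution that is smooth for $t>0$?
\item[Q2:] For which data, and in which scale-invariant classes, is the solution unique?
\end{itemize}
Our first theorem shows that there is no restriction at all in Q1.

\begin{thm}[Existence]\label{thm-exist}
Let $N\geq1$ and $\alpha\in(0,1]$. There is a constant $C_*$, depending only on $N$ and $\alpha$, with the following property. Let $m^0:\R^N\to\S^2$ be measurable, and let $Q\in\S^2$, $q\in(2,\infty)$ and $\ve>0$. Then \eqref{LLG} has a solution $m\in C^\infty(\R^N\times(0,\infty);\S^2)$ such that
\begin{enumerate}[label=(\roman*)]
\item $m(x,t)\to m^0(x)$ as $t\to0^+$, for almost every $x$;
\item $[m]_q+[m]_\infty\leq\ve$ and $[m]_{\Car}\leq C_*$;
\item $m(t)-Q\in H^1(\R^N)$ for every $t>0$, and $m(t)\to Q$ uniformly as $t\to\infty$.
\end{enumerate}
\end{thm}

The vector $Q$ is unrelated to $m^0$. This freedom is a special case of a much stronger property. We call \emph{frame} a smooth map $\RR:\R^N\times[0,T]\to SO(3)$, $T<\infty$, all of whose derivatives are bounded. A solution of \eqref{LLG} is \emph{regular} if it has the form $v=\RR e_3$ for some frame, where $e_3=(0,0,1)$. For instance, a solution with bounded derivatives is regular if its initial value depends on one variable only, or is constant outside a ball (see Section~\ref{sec-frame}).

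\begin{thm}[Approximation]\label{thm-dense}
Let $v$ be a regular solution on $\R^N\times[0,T]$ and let $\Omega\subset\R^N$ be open, possibly all of $\R^N$. Let $m^0:\R^N\to\S^2$ be any measurable map equal to $v(0)$ outside $\Omega$. Given $q\in(2,\infty)$ and $\ve\in(0,T)$, there is a solution $m\in C^\infty(\R^N\times(0,T];\S^2)$ of \eqref{LLG} such that
\begin{enumerate}[label=(\roman*)]
\item $m(t)\to m^0$ as $t\to0^+$, almost everywhere in $\R^N$ and uniformly outside $\Omega$;
\item $[m-v]_q+[m-v]_\infty\leq\ve$ and $[m-v]_{\Car}\leq C_*$;
\item $m(t)-v(t)\in H^1\cap W^{1,\infty}$ for all $t\in(0,T]$, with norm at most $\ve$ for $t\in[\ve,T]$;
\item if $\Omega$ is bounded, then $\nabla(m-v)\in L^2(\R^N\times(0,T))$, and $m(t)-v(t)\to m^0-v(0)$ in $L^2(\R^N)$ as $t\to0^+$.
\end{enumerate}
\end{thm}

We deduce the following answer to Q2. Part (i) is the usual energy argument, and is included to show that (ii) is sharp.

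\begin{cor}\label{cor-unique}
Let $m^0:\R^N\to\S^2$ be measurable. Consider solutions that are smooth on $\R^N\times(0,T]$ and converge to $m^0$ almost everywhere as $t\to0^+$.
\begin{enumerate}[label=(\roman*)]
\item At most one of them satisfies $[m]_2<\infty$.
\item For every $q>2$ and $\ve>0$, uncountably many of them belong to $X$ and satisfy $[m]_q\leq\ve$.
\item Suppose that $m^0$ is locally constant outside an open ball $\Omega$. If $T$ is small enough, infinitely many of them belong to $X$, satisfy $\nabla m\in L^2(\R^N\times(0,T))$, and converge to $m^0$ in $L^2(\R^N)$ and uniformly outside $\Omega$.
\end{enumerate}
\end{cor}

Let us comment on these statements.
\begin{enumerate}[label=(\alph*)]
\item The bound on $[m]_{\Car}$ makes $|\nabla m|^2$ locally integrable up to $t=0$. Hence $m$ solves the Cauchy problem in the sense of distributions. The datum is attained in $L^p_{\rm loc}$ for all $p<\infty$.
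\item Corollary~\ref{cor-unique}(iii) covers all step functions on the line, and the constant maps in any dimension. It confirms, for every $\alpha\in(0,1]$ and every jump, the ill-posedness suggested in \cite{GdL15}. It also shows that non-uniqueness is not an effect of spatial infinity.
\item The uniqueness results of \cite{Wang,GdL19} assume that both $[m]_\infty$ and $[m]_{\Car}$ are small. By Theorem~\ref{thm-exist}, smallness of the second cannot be relaxed to boundedness, however small the first is.
\item Taking $v=m_{c_0,\alpha}(x_1,t+t_0)$ with $t_0$ small, we see that every self-similar solution of \cite{GdL15} is a uniform limit, on compact subintervals of $(0,\infty)$, of solutions issued from one arbitrarily prescribed datum.
\item Theorem~\ref{thm-exist} applies to smooth data whose classical solution blows up. It says nothing about that classical solution: it produces other solutions, and no energy inequality is asserted at $t=0$. Our solutions are not claimed to be self-similar. The constants degenerate as $\alpha\to0$, and the undamped equation is not covered.
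\end{enumerate}

The proof rests on one observation. Suppose that the datum of a smooth solution is displaced, rapidly and symmetrically, along great circles. The damping removes the oscillation almost at once, and afterwards the solution is almost unchanged. This operation can be repeated on finer and finer scales with arbitrarily small total effect at positive times. At a typical point $x$, however, the successive data perform a random walk on $\S^2$. We choose each step along the great circle through $m^0(x)$. Since the sphere is compact, the walk can be made to converge to $m^0(x)$, and its expected quadratic variation is bounded. The first fact gives the initial condition and the second gives the bound on $[m]_{\Car}$.

Several ideas here have precedents. Iteration with widely separated frequencies comes from convex integration \cite{Nash,DS}. Cascades from small to large scales were used to produce distinct smooth Navier--Stokes solutions in the Koch--Tataru class by Coiculescu and Palasek \cite{CP} and by Cheskidov, Dai and Palasek \cite{CDP}. The link between harmonic maps and manifold-valued martingales with prescribed limit goes back to Kendall \cite{Kendall} and Picard \cite{Picard}. Stopped walks with vanishing steps were used by Kahane \cite{Kahane} to construct singular objects that look almost constant at small scales. Finally, when $\alpha=1$ and the datum lies in a great circle, existence and non-uniqueness are elementary, since one can apply the linear heat equation to any bounded lifting. To our knowledge, Theorems~\ref{thm-exist} and \ref{thm-dense} are new for general data, even when $N=1$ or $\alpha=1$.

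The paper is organized as follows. In Section~\ref{sec-frame} we write \eqref{LLG} as a semilinear equation relative to a frame. Section~\ref{sec-osc} studies a single oscillation, and Section~\ref{sec-proofs} contains the iteration and the proofs of the results above. In the Appendix we treat the case $\alpha=1$ with a general target.

\section{The LLG equation in a moving frame}\label{sec-frame}

The letter $C$ denotes constants that depend only on $N$ and $\alpha$. We write $B=L^2\cap L^\infty$, with $\|f\|_B=\|f\|_{L^2}+\|f\|_{L^\infty}$, and
\[
\mu=\alpha+i\beta,\qquad S(t)=e^{\mu t\Delta}.
\]
The kernel of $S(t)$ has modulus $(4\pi t)^{-N/2}e^{-\alpha|x|^2/(4t)}$. Hence, for $1\leq p\leq\infty$,
\begin{equation}\label{semigroup}
\|S(t)f\|_{L^p}+\sqrt t\,\|\nabla S(t)f\|_{L^p}\leq C\|f\|_{L^p},\qquad
\|\nabla S(t)f\|_{L^\infty}\leq Ct^{-\frac12-\frac N4}\|f\|_{L^2}.
\end{equation}
Let
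\[
\PP(\zeta)=\frac{(2\operatorname{Re}\zeta,\ 2\operatorname{Im}\zeta,\ 1-|\zeta|^2)}{1+|\zeta|^2},\qquad\zeta\in\C,
\]
be the inverse stereographic projection. It is $2$-Lipschitz, and $\PP(\zeta)$ makes the angle $2\arctan|\zeta|$ with $e_3$. It is classical (see \cite{GdL19}) that $\PP(\zeta)$ solves \eqref{LLG} if and only if
\begin{equation}\label{stereo}
\partial_t\zeta=\mu\Delta\zeta+g(\zeta,\nabla\zeta),\qquad g(\zeta,p)=-\frac{2\mu\,\bar\zeta}{1+|\zeta|^2}\sum_kp_k^2.
\end{equation}
We shall use that $g(-\zeta,-p)=-g(\zeta,p)$ and
\begin{equation}\label{g-lip}
|g(\zeta,p)-g(\zeta',p')|\leq C(|p|+|p'|)^2|\zeta-\zeta'|+C(|p|+|p'|)|p-p'|.
\end{equation}
Our solutions may cover the whole sphere, so we let the pole of the projection move.

\begin{lemma}\label{lem-frame}
Let $\RR$ be a frame. The map $m=\RR\,\PP(\zeta)$ solves \eqref{LLG} if and only if
\begin{equation}\label{eq-frame}
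\partial_t\zeta=\mu\Delta\zeta+g(\zeta,\nabla\zeta)+F(x,t,\zeta,\nabla\zeta).
\end{equation}
Here $F$ is real-affine in $\nabla\zeta$, and its coefficients are smooth and bounded, with all their derivatives, for $|\zeta|\leq1$. Moreover, $F(x,t,0,0)=0$ wherever $\RR e_3$ satisfies \eqref{LLG}.
\end{lemma}

\begin{proof}
Equation \eqref{LLG} reads $\partial_tm=(\alpha+\beta\,m\times)(\Delta m)^\top$, where $\top$ denotes the tangential part. For $m=\RR n$ it becomes
\[
\partial_tn=(\alpha+\beta\,n\times)\Big(\Delta n+2\sum_k\RR^{-1}(\partial_k\RR)\,\partial_kn+\RR^{-1}(\Delta\RR)\,n\Big)^{\top}-\RR^{-1}(\partial_t\RR)\,n.
\]
This is \eqref{LLG} for $n$, with an additional tangent term that is affine in $\nabla n$. Put $n=\PP(\zeta)$ and apply the inverse of the differential of $\PP$. The last assertion follows by taking $\zeta=0$.
\end{proof}

In particular, for a constant $M$ depending on $\RR$ and for $|\zeta|,|\zeta'|\leq1$,
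\begin{equation}\label{F-lip}
|F(x,t,\zeta,p)-F(x,t,\zeta',p')|\leq M(1+|p|+|p'|)|\zeta-\zeta'|+M|p-p'|.
\end{equation}

Frames are obtained by parallel transport. If $v(0)$ depends only on $x_1$, solve $\partial_1\RR=[v\times\partial_1v]\RR$ at $t=0$, where $[\omega]$ is the matrix of $\omega\times\cdot$. If $v(0)$ is constant outside a ball, do the same along rays from the origin; the result is homogeneous of degree zero for large $|x|$. In both cases, extend in time by $\partial_t\RR=[v\times\partial_tv]\RR$. If $v$ has bounded derivatives, this gives a frame with $\RR e_3=v$.

We call $\zeta$ a \emph{mild solution} of \eqref{eq-frame} if it satisfies the corresponding Duhamel formula with the semigroup $S$. The next two lemmas are standard.

\begin{lemma}\label{lem-reg}
Let $\zeta$ be a mild solution of \eqref{eq-frame} on $[t_0,t_1]$, with $|\zeta|\leq1$ and $|\nabla\zeta|\leq L$. For every $\tau>0$, all derivatives of $\zeta$ are bounded on $\R^N\times[t_0+\tau,t_1]$, by constants depending only on their order and on $\RR$, $L$, $\tau$, $N$, $\alpha$. If $\zeta(t_0)$ has bounded derivatives of all orders, then so does $\zeta$ on $\R^N\times[t_0,t_1]$.
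\end{lemma}

\begin{proof}
The nonlinear term is bounded, so the Duhamel formula bounds $\zeta$ in the H\"older space $C^{5/4}$. A bound in $C^\sigma$, with $\sigma>1$ not an integer, bounds the nonlinear term in $C^{\sigma-1}$. For $t\leq1$, the operator $S(t)$ maps $C^{\sigma-1}$ to $C^{\sigma+1/2}$ with norm $O(t^{-3/4})$. We therefore gain half a derivative at each iteration. Time derivatives are read from the equation.
\end{proof}

\begin{lemma}\label{lem-small}
There is $\delta_0>0$ such that, if $\delta=\|\zeta^0\|_B+\|\nabla\zeta^0\|_B\leq\delta_0$, then \eqref{stereo} has a global mild solution with datum $\zeta^0$ and
\begin{equation}\label{small}
\sup_{t\geq0}\Big(\|\zeta(t)\|_B+(1+t)^{1/2}\|\nabla\zeta(t)\|_{L^2}+(1+t)^{3/4}\|\nabla\zeta(t)\|_{L^\infty}\Big)\leq C\delta.
\end{equation}
\end{lemma}

\begin{proof}
Use the left-hand side of \eqref{small} as a norm. By \eqref{semigroup}, $S(t)\zeta^0$ has norm at most $C\delta$. On a ball of radius $\rho\leq1$, \eqref{g-lip} bounds the difference of two nonlinear terms by $C\rho(1+t)^{-5/4}$ in $L^2$ and by $C\rho(1+t)^{-3/2}$ in $L^\infty$, times the norm of the difference. Now apply \eqref{semigroup} to the Duhamel integral. To estimate its gradient in $L^\infty$ for $t\geq1$, use the $L^2$ bound on $(0,t/2)$ and the $L^\infty$ bound on $(t/2,t)$. The Duhamel map thus has Lipschitz constant $C\rho$, and it is a contraction for $\rho=C\delta$ small.
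\end{proof}

\section{Oscillating initial data}\label{sec-osc}

\subsection{A periodic problem}

The basic oscillation is a one-dimensional periodic solution. A symmetry forces it to relax exactly to its centre, in spite of the precession.

\begin{lemma}\label{lem-cell}
There is $\theta_0>0$ such that, for $\xi\in\C$ with $|\xi|\leq\theta_0$, the problem
\[
\partial_\tau\gamma=\mu\,\partial_z^2\gamma+g(\gamma,\partial_z\gamma),\qquad\gamma|_{\tau=0}=\xi\cos z,
\]
has a global classical solution $\gamma(\xi;z,\tau)$, which is $2\pi$-periodic in $z$ and satisfies
\[
|\gamma|+|\partial_z\gamma|\leq C|\xi|e^{-\alpha\tau/2},\qquad
|\nabla_\xi^a\partial_z^b\gamma|\leq Ce^{-\alpha\tau/2}\quad(0\leq a,b\leq2).
\]
\end{lemma}

\begin{proof}
Let $Z_k$ be the space of continuous maps $f:[0,\infty)\to H^k(\R/2\pi\Z)$ such that $f(z+\pi,\tau)=-f(z,\tau)$ and $\sup_\tau e^{\alpha\tau/2}\|f(\tau)\|_{H^k}<\infty$. Such functions have only odd Fourier modes. On these modes, $e^{\mu\tau\partial_z^2}$ maps $H^2$ to $H^3$ with norm at most $C\tau^{-1/2}e^{-3\alpha\tau/4}$. So the Duhamel operator is bounded from $Z_2$ to $Z_3$.

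Since $g$ is odd and $H^2$ is an algebra, $\gamma\mapsto g(\gamma,\partial_z\gamma)$ is a real-analytic map from a neighbourhood of $0$ in $Z_3$ into $Z_2$. It vanishes to third order at $0$. The free solution $\xi e^{-\mu\tau}\cos z$ belongs to $Z_3$. The implicit function theorem now gives a solution $\gamma\in Z_3$, which depends smoothly on $\xi$ and vanishes for $\xi=0$. The bounds follow from $H^3\subset C^2$.
\end{proof}

\subsection{Adding an oscillation to a regular solution}

In the next proposition, the admissible amplitude and the constant $C$ do not depend on the solution being perturbed. This is what makes an iteration possible.

\begin{prop}\label{prop-step}
There is $\theta_1\in(0,1]$, depending only on $N$ and $\alpha$, with the following property. Let $v=\RR e_3$ be a regular solution on $[0,T]$, and let $\xi\in C_c^\infty(\R^N;\C)$ satisfy $|\xi|\leq\theta_1$. For all sufficiently small $\ell>0$ there is a regular solution $v'$ on $[0,T]$ with
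\begin{equation}\label{new-datum}
v'(x,0)=\RR(x,0)\,\PP\big(\xi(x)\cos(x_1/\ell)\big).
\end{equation}
Moreover $v'-v\in C([0,T];L^2)$ and, with $E(t)=e^{-\alpha t/(2\ell^2)}$,
\begin{equation}\label{step-bound}
|v'-v|\leq C|\xi|E+\rho,\qquad|\nabla(v'-v)|\leq\frac C\ell|\xi|E+\frac{\rho}{\ell+\sqrt t}.
\end{equation}
The function $\rho(x,t)\geq0$ satisfies $\sup_t\|\rho(t)\|_B\leq M\ell$, where $M$ does not depend on $\ell$.
\end{prop}

\begin{proof}
The letter $M$ stands for constants that may depend on $\RR$, $\xi$ and $T$, but not on $\ell\leq1$. Let $K=\supp\xi$. We seek $v'=\RR\,\PP(\zeta)$, with
\[
\zeta=\Gamma+w,\qquad\Gamma(x,t)=\gamma\big(\xi(x);x_1/\ell,t/\ell^2\big),\qquad w(0)=0.
\]
By Lemma~\ref{lem-cell}, $\Gamma$ is supported in $K$ and
\begin{equation}\label{Gamma}
|\Gamma|\leq C|\xi|E,\qquad|\nabla\Gamma|\leq\big(C\ell^{-1}|\xi|+M\mathbf 1_K\big)E.
\end{equation}
We take $\theta_1\leq\theta_0$ so small that $|\Gamma|\leq1/2$. Write $G(\zeta)=g(\zeta,\nabla\zeta)+F(x,t,\zeta,\nabla\zeta)$, and consider the error
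\[
R=\mu\Delta\Gamma+G(\Gamma)-\partial_t\Gamma.
\]
The terms of order $\ell^{-2}$ cancel, by the equation for $\gamma$. Every remaining term contains a derivative of $\xi$, or comes from $F$. Since $v$ is a solution, $F(x,t,0,0)=0$, and so $|F(x,t,\Gamma,\nabla\Gamma)|\leq M(|\Gamma|+|\nabla\Gamma|)$. Therefore
\begin{equation}\label{error}
\|R(t)\|_B\leq M\ell^{-1}E(t).
\end{equation}
It remains to solve
\begin{equation}\label{fixed}
w(t)=\int_0^tS(t-s)\big(R+G(\Gamma+w)-G(\Gamma)\big)(s)\,ds.
\end{equation}

\emph{Linear estimates.} For $\Lambda\geq1$, define
\[
\|w\|_*=\sup_{0\leq t\leq T}e^{-\Lambda t}\Big(\|w(t)\|_B+(\ell+\sqrt t)\|\nabla w(t)\|_B\Big).
\]
Suppose that $\|f(t)\|_B\leq e^{\Lambda t}h(t)$. By \eqref{semigroup} and $\sqrt t\leq\sqrt s+\sqrt{t-s}$, the Duhamel integral of $f$ has norm at most $C\,I(h)$, where
\[
I(h)=\sup_{t\leq T}\int_0^te^{-\Lambda(t-s)}\Big(1+\frac{\ell+\sqrt s}{\sqrt{t-s}}\Big)h(s)\,ds.
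\]
We have
\begin{equation}\label{I}
I\Big(\frac E{\ell^2}\Big)\leq C,\qquad I\Big(\frac1{\ell^2+t}\Big)\leq C\log\Big(2+\frac T{\ell^2}\Big),\qquad I\Big(\frac1{\ell+\sqrt t}\Big)\leq\frac C{\sqrt\Lambda}.
\end{equation}
Indeed, in the first two cases $(\ell+\sqrt s)h(s)\leq Cs^{-1/2}$, and $\int_0^t(s(t-s))^{-1/2}ds=\pi$. In the third case the integrand is at most $e^{-\Lambda(t-s)}(s^{-1/2}+(t-s)^{-1/2})$.

\emph{Contraction.} We work in the ball $\|w\|_*\leq\ell^{1/2}$. Given $\Lambda$, take $\ell$ so small that $e^{\Lambda T}\ell^{1/2}\leq\ell^{1/3}\leq1/2$ and $|\nabla\Gamma|\leq C\theta_1\ell^{-1}E$. In this ball,
\[
|\Gamma+w|\leq1,\qquad|\nabla(\Gamma+w)|\leq\frac{C\theta_1}\ell E+\frac{\ell^{1/3}}{\ell+\sqrt t}\leq\frac C{\ell+\sqrt t}.
\]
By \eqref{g-lip} and \eqref{F-lip}, for $w$ and $w'$ in the ball,
\[
\|G(\Gamma+w)-G(\Gamma+w')\|_B\leq e^{\Lambda t}\|w-w'\|_*\Big(\frac{C\theta_1}{\ell^2}E+\frac{C\ell^{1/3}}{\ell^2+t}+\frac M{\ell+\sqrt t}\Big),
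\]
with $M$ independent of $\Lambda$. In view of \eqref{I}, the right-hand side of \eqref{fixed} is Lipschitz in $w$ with constant
\[
C\theta_1+C\ell^{1/3}\log(2+T\ell^{-2})+M\Lambda^{-1/2}.
\]
We make this at most $1/2$ by choosing first $\theta_1$, in terms of $N$ and $\alpha$ only, then $\Lambda$, and finally $\ell$. By \eqref{error} and \eqref{I}, the image of $w=0$ has norm at most $M\ell$. For small $\ell$ we thus obtain a fixed point. Absorbing $e^{\Lambda T}$ into $M$, it satisfies
\begin{equation}\label{w}
\|w(t)\|_B+(\ell+\sqrt t)\|\nabla w(t)\|_B\leq M\ell,\qquad0\leq t\leq T.
\end{equation}

\emph{Conclusion.} The function $\zeta=\Gamma+w\in C([0,T];L^2)$ is a mild solution of \eqref{eq-frame}, with bounded gradient and datum in $C_c^\infty$. By Lemma~\ref{lem-reg}, all its derivatives are bounded. Let $\mathcal O(\zeta)$ be the rotation that takes $e_3$ to $\PP(\zeta)$ along the shortest arc. It depends smoothly on $\zeta$, so $\RR\,\mathcal O(\zeta)$ is a frame and $v'$ is regular.

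Finally, $v'-v=\RR(\PP(\zeta)-e_3)$ gives
\[
|v'-v|\leq2|\zeta|,\qquad|\nabla(v'-v)|\leq2|\nabla\zeta|+M|\zeta|.
\]
Since $(\ell+\sqrt t)E\leq C\ell$, the bounds \eqref{Gamma} and \eqref{w} imply \eqref{step-bound}, with
\[
\rho=M\big(\ell\mathbf 1_K+|w|+(\ell+\sqrt t)|\nabla w|\big).\qedhere
\]
\end{proof}

\subsection{Choice of the amplitude}

We now choose $\xi$ so that \eqref{new-datum} is closer to the target $m^0$ than $v(0)$ is. Closeness is measured by a concave function of the geodesic distance. Let
\[
V(d)=d(4\pi-d).
\]
This function increases on $[0,2\pi]$. For $d\in[0,\pi]$ it satisfies $3\pi d\leq V(d)\leq3\pi^2$.

\begin{lemma}\label{lem-walk}
Let $\RR^0:\R^N\to SO(3)$ be smooth. Let $m^0:\R^N\to\S^2$ be measurable and equal to $\RR^0e_3$ outside an open set $\Omega$, and put $d=\dist(m^0,\RR^0e_3)$. Given $\theta\in(0,1]$ and $L,\eta>0$, there is $\xi\in C_c^\infty(\Omega;\C)$ with
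\[
|\xi|\leq\theta,\qquad\int_{|x|<L}\Big||\xi|-\frac{\theta d}\pi\Big|\,dx\leq\eta,
\]
and with the following property. For all sufficiently small $\ell$, the function $d_\ell=\dist\big(m^0,\RR^0\PP(\xi\cos(x_1/\ell))\big)$ satisfies
\begin{equation}\label{gain}
\int_D\Big(V(d_\ell)+\frac12|\xi|^2\Big)dx\leq\int_DV(d)\,dx+\eta\qquad\text{for every cube }D.
\end{equation}
\end{lemma}

\begin{proof}
Write $(\RR^0)^{-1}m^0=(\sin d\cos\vartheta,\sin d\sin\vartheta,\cos d)$ with $\vartheta$ measurable, and set
\[
\xi^*=\frac{\theta d}\pi\,e^{i\vartheta}\,\mathbf 1_{\{|x|<L\}}.
\]
This function vanishes outside $\Omega$. For $\omega\in\C$, let
\[
H(x,\omega)=V\big(\dist(m^0(x),\RR^0(x)\PP(\omega))\big),
\]
which is Lipschitz in $\omega$, uniformly in $x$. Brackets $\langle\cdot\rangle$ will denote the mean over $z\in[0,2\pi]$.

The point $\RR^0\PP(\xi^*\cos z)$ is obtained by moving from $\RR^0e_3$ towards $m^0$, along a minimizing great circle, through the signed angle $s=2\arctan(|\xi^*|\cos z)$. Since $|s|\leq2|\xi^*|\leq d$, its distance to $m^0$ is at most $d-s\in[0,2\pi]$. Hence
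\[
H(x,\xi^*\cos z)\leq V(d-s)=V(d)-V'(d)s-s^2.
\]
We have $\langle s\rangle=0$ and $|s|\geq|\xi^*\cos z|$, so
\begin{equation}\label{concave}
\langle H(x,\xi^*\cos z)\rangle\leq V(d)-\tfrac12|\xi^*|^2.
\end{equation}
Choose $\xi\in C_c^\infty(\Omega)$, with $|\xi|\leq\theta$, close to $\xi^*$ in $L^1(\R^N)$. The function $\bar H(x)=\langle H(x,\xi(x)\cos z)\rangle$ then satisfies
\[
\bar H+\tfrac12|\xi|^2\leq V(d)+C|\xi-\xi^*|,
\]
and we may assume that $(1+C)\|\xi-\xi^*\|_{L^1}\leq\eta/2$.

The difference $V(d_\ell)-\bar H$ is bounded and supported in $K=\supp\xi$. It converges weak-$*$ to zero as $\ell\to0$. To see this, approximate $z\mapsto H(x,\xi(x)\cos z)$ uniformly by its Fej\'er sums, whose coefficients are bounded measurable functions of $x$, and apply the Riemann--Lebesgue lemma. As $D$ ranges over all cubes, the functions $\mathbf 1_{D\cap K}$ form a relatively compact subset of $L^1$. Hence $\int_D(V(d_\ell)-\bar H)\to0$ uniformly in $D$, which proves \eqref{gain}.
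\end{proof}

\section{Proof of the main results}\label{sec-proofs}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm-dense}}]
Let $\kappa\in(0,\theta_1]$, to be fixed in Step 4, and set
\[
\theta_j=\kappa j^{-1/2},\qquad j\geq1.
\]
This sequence tends to zero and is $q$-summable, whereas $\sum\theta_j^2=\infty$.

\medskip
\emph{Step 1. The iteration.} We construct regular solutions $v^j$ on $[0,T]$, with $v^j(0)=m^0$ outside $\Omega$, and positive numbers $\lambda_j$, $\tau_j$, $\ell_j$. We write
\[
d_j=\dist(m^0,v^j(0)),\qquad V_j=V(d_j).
\]
Start from $v^0=v$, $\lambda_0=\ell_0=1$ and $\tau_0=\ve$. Let $j\geq1$, and assume that stage $j-1$ is complete.

First choose a power of two $\lambda_j\leq\min(\ell_{j-1},\lambda_{j-1}/2)$ such that
\begin{equation}\label{c1}
\int_{|x|<j}|V_{j-1}-\mathbb E_jV_{j-1}|\,dx\leq2^{-j},
\end{equation}
where $\mathbb E_j$ denotes averaging over the dyadic cubes of side $\lambda_j$. Choose also $\tau_j\leq\tau_{j-1}/2$ such that
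\begin{equation}\label{c2}
\|v^{j-1}(t)-v^{j-1}(0)\|_{L^\infty}\leq2^{-j}\qquad\text{for }0\leq t\leq\tau_j.
\end{equation}

Next apply Lemma~\ref{lem-walk} to the initial value of a frame of $v^{j-1}$, with $\theta=\theta_j$, $L=j$ and $\eta=2^{-j}\lambda_j^N$. Call the resulting amplitude $\xi_j$. Let $v^j$ be given by Proposition~\ref{prop-step}, applied to $v^{j-1}$ and $\xi_j$ with a small $\ell_j\leq\ell_{j-1}/2$. Let $E_j$ and $\rho_j$ be the functions in \eqref{step-bound}, and put
\[
h_j(t)=\frac{\|\rho_j(t)\|_B}{\ell_j+\sqrt t}.
\]
As $\ell_j\to0$, we have $\|h_j\|_{L^2(0,T)}^2\leq M\ell_j^2\log(1+T\ell_j^{-2})\to0$, and $\ell_j^{-1}E_j\to0$ uniformly on $[\tau_j,T]$. We can therefore take $\ell_j$ so small that
\begin{gather}
\int_D\Big(V_j+\frac12|\xi_j|^2\Big)\leq\int_DV_{j-1}+2^{-j}\lambda_j^N\qquad\text{for every cube }D,\label{c3}\\
\sup_t\|\rho_j(t)\|_B+\|h_j\|_{L^2(0,T)}\leq2^{-j}\kappa,\label{c4}\\
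\|v^j(t)-v^{j-1}(t)\|_{H^1\cap W^{1,\infty}}\leq2^{-j}\kappa\qquad\text{for }\tau_j\leq t\leq T.\label{c5}
\end{gather}
This completes stage $j$.

Summing \eqref{c3} over $j>J$, and using $0\leq V_j\leq3\pi^2$ and $\lambda_j\leq\ell_J$, we obtain
\begin{equation}\label{square}
\sum_{j>J}\int_D|\xi_j|^2\leq Cr^N\qquad\text{for every cube $D$ of side }r\geq\ell_J.
\end{equation}

\medskip
\emph{Step 2. The limit solution.} By \eqref{c5}, for every $\tau>0$ the sequence $v^j-v$ converges in $H^1\cap W^{1,\infty}$, uniformly for $t\in[\tau,T]$. Let $m=\lim v^j$. It takes values in $\S^2$, and it satisfies (iii) provided that $\kappa\leq\ve$.

Fix $\tau>0$. Choose $j$ such that $|v^i-v^j|\leq1$ on $\R^N\times[\tau,T]$ for all $i\geq j$, and let $\RR^j$ be a frame of $v^j$. On this set, $v^i=\RR^j\PP(\zeta^i)$, where $|\zeta^i|\leq1$ and $\nabla\zeta^i$ is bounded uniformly in $i$. Lemmas~\ref{lem-frame} and \ref{lem-reg} bound all derivatives of $\zeta^i$ on $[2\tau,T]$, uniformly in $i$. Hence $m$ is a smooth solution on $\R^N\times(0,T]$, with bounded derivatives away from $t=0$.

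\medskip
\emph{Step 3. The initial condition.} We first show that $d_j\to0$ almost everywhere. Fix a unit dyadic cube $D$, regarded as a probability space, and let $Y_j=\mathbb E_jV_{j-1}$. Applying \eqref{c3} to the dyadic cubes of side $\lambda_j$, we get
\[
\mathbb E_jY_{j+1}=\mathbb E_jV_j\leq Y_j+2^{-j}.
\]
Thus $Y_j+2^{1-j}$ is a nonnegative supermartingale, and it converges almost everywhere. By \eqref{c1}, $Y_j-V_{j-1}\to0$ almost everywhere. So $V_j$ converges almost everywhere in $D$.

On the other hand, \eqref{square} with $J=0$ gives $\sum_j\int_D|\xi_j|^2<\infty$. By Lemma~\ref{lem-walk}, the functions $|\xi_j|$ and $\theta_jd_{j-1}/\pi$ are bounded by $1$, and they differ by at most $2^{-j}$ in $L^1(D)$ for large $j$. It follows that
\[
\sum_j\theta_j^2\,d_{j-1}(x)^2<\infty\qquad\text{for almost every }x\in D.
\]
Since $\sum\theta_j^2=\infty$, we get $\liminf d_j=0$ almost everywhere. The limit of $V_j$ is therefore zero, and $d_j\leq V_j/(3\pi)\to0$ almost everywhere.

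Now let $\tau_{j+1}\leq t\leq\tau_j$. By \eqref{c5}, $|m(t)-v^j(t)|\leq2^{-j}$. By \eqref{step-bound} and \eqref{c4}, $|v^j(t)-v^{j-1}(t)|\leq C\theta_j+2^{-j}$. Together with \eqref{c2}, this yields
\[
\|m(t)-v^{j-1}(0)\|_{L^\infty}\leq C\theta_j+3\cdot2^{-j}.
\]
The right-hand side tends to zero. Since $v^{j-1}(0)\to m^0$ almost everywhere, and $v^{j-1}(0)=m^0$ outside $\Omega$, we have proved (i).

\medskip
\emph{Step 4. The scale-invariant bounds.} Let $\phi_j(t)=\sqrt t\,\ell_j^{-1}E_j(t)$. Since $\ell_{j+1}\leq\ell_j/2$, we have $\sum_j\phi_j(t)\leq C$ for all $t$. Also $\int_0^\infty\phi_j\,dt/t\leq C$. H\"older's inequality then gives, for any sequence $c_j\geq0$,
\begin{equation}\label{lacunary}
\Big\|\sum_jc_j\phi_j\Big\|_{L^p(dt/t)}\leq C\Big(\sum_jc_j^p\Big)^{1/p},\qquad2\leq p\leq\infty,
\end{equation}
with the usual meaning for $p=\infty$. By \eqref{step-bound},
\begin{equation}\label{pointwise}
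\sqrt t\,|\nabla(m-v)(x,t)|\leq C\sum_j|\xi_j(x)|\phi_j(t)+\sqrt t\sum_j\frac{\rho_j(x,t)}{\ell_j+\sqrt t}.
\end{equation}
The last term is at most $\sum_j\sqrt t\,h_j(t)$. By \eqref{c4}, its norm is at most $\kappa$ in $L^2(dt/t)$ and in $L^\infty$, hence in every intermediate space. Using $|\xi_j|\leq\theta_j$ and \eqref{lacunary}, we find
\[
[m-v]_q+[m-v]_\infty\leq C\kappa\Big(\sum_jj^{-q/2}\Big)^{1/q}.
\]
We fix $\kappa\leq\ve$ so that the right-hand side is at most $\ve$.

To estimate $[m-v]_{\Car}$, let $D$ be a cube of side $r$, and let $J\geq1$ be the least index with $\ell_J\leq r$. We split the first sum in \eqref{pointwise} at $J$. For the large scales,
\[
\sum_{j<J}|\xi_j|\ell_j^{-1}E_j\leq\sum_{j<J}\ell_j^{-1}\leq\frac2r,
\]
and the square of this bound has integral $4r^N$ over $D\times(0,r^2)$. For the small scales we use \eqref{lacunary} with $p=2$ and $c_j=|\xi_j(x)|$, followed by $|\xi_J|\leq1$ and \eqref{square}:
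\[
\int_D\int_0^\infty\Big(\sum_{j\geq J}|\xi_j|\ell_j^{-1}E_j\Big)^2dt\,dx\leq C\sum_{j\geq J}\int_D|\xi_j|^2\leq Cr^N.
\]
The remainders contribute at most $r^N\|\sum_jh_j\|_{L^2(0,T)}^2\leq r^N$. Hence $[m-v]_{\Car}$ is bounded in terms of $N$ and $\alpha$ only, and (ii) is proved.

\medskip
\emph{Step 5. Bounded $\Omega$.} All the $\xi_j$ are then supported in one cube, so $\sum_j\|\xi_j\|_{L^2}^2<\infty$ by \eqref{square}. Together with \eqref{lacunary}, \eqref{pointwise} and \eqref{c4}, this gives $\nabla(m-v)\in L^2(\R^N\times(0,T))$.

In $L^2(\Omega)$, the convergence in (iv) follows from (i) by dominated convergence. In $L^2(\R^N\setminus\Omega)$, the norm of $v^j(t)-v^{j-1}(t)$ is at most $2^{-j}$, by \eqref{step-bound} and \eqref{c4}. For each $j$ it tends to zero with $t$. Summing over $j$ completes the proof.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm-exist}}]
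Apply Theorem~\ref{thm-dense} with $v\equiv Q$, $\Omega=\R^N$, $T=1$, and a small $\delta<1/2$ in place of $\ve$. Let $\RR$ be a constant rotation with $\RR e_3=Q$. For $1/2\leq t\leq1$ we have $m=\RR\,\PP(\zeta)$, where $\zeta$ solves \eqref{stereo} and $\|\zeta(t)\|_B+\|\nabla\zeta(t)\|_B\leq C\delta$.

Continue $\zeta$ to $t\geq1$ by Lemma~\ref{lem-small}. The extended function is a mild solution on $[1/2,\infty)$, so it is smooth by Lemma~\ref{lem-reg}. For $t\geq1$,
\[
\|m(t)-Q\|_{H^1}\leq C\delta,\qquad\|\nabla m(t)\|_{L^\infty}\leq C\delta\,t^{-3/4}.
\]
The times $t\geq1$ therefore add at most $C\delta$ to each of $[m]_q$, $[m]_\infty$ and $[m]_{\Car}$. By interpolation, these two bounds also give $\|m(t)-Q\|_{L^\infty}\to0$. We conclude by taking $\delta$ small and enlarging $C_*$.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary~\ref{cor-unique}}]
(i) Let $m$ and $\tilde m$ be two such solutions. Put $e=m-\tilde m$ and $h=\|\nabla m\|_{L^\infty}+\|\nabla\tilde m\|_{L^\infty}$, so that $h\in L^2(0,T)$. We have
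\[
\partial_te=\alpha\Delta e+\beta\div(m\times\nabla e+e\times\nabla\tilde m)+\alpha\big(|\nabla m|^2m-|\nabla\tilde m|^2\tilde m\big).
\]
Test this equation with $\psi e$, where $\psi=\exp(-\sqrt{1+|x|^2})$. Since $\partial_ke\cdot(m\times\partial_ke)=0$,
\begin{align*}
\frac12\frac d{dt}\int\psi|e|^2&\leq-\alpha\int\psi|\nabla e|^2+C(1+h)\int\psi|e||\nabla e|+C(1+h^2)\int\psi|e|^2\\
&\leq C(1+h^2)\int\psi|e|^2.
\end{align*}
As $\int\psi|e|^2\to0$ when $t\to0^+$, Gronwall's lemma gives $e=0$.

(ii) Let $Q$ vary in Theorem~\ref{thm-exist}. By part (iii) of that theorem, different vectors $Q$ give solutions that differ at every positive time.

(iii) Choose a smooth map $v_0:\R^N\to\S^2$ that equals $m^0$ outside $\Omega$ and differs from $m^0$ on a set of positive measure. Parallel transport provides a time-independent frame $\RR$ with $\RR e_3=v_0$. For this frame, $F(x,t,0,0)$ has compact support in $x$, by Lemma~\ref{lem-frame}. We solve \eqref{eq-frame} with $\zeta(0)=0$ on a short interval $[0,T]$, by contraction in the norm $\sup_t(\|\zeta\|_B+\|\nabla\zeta\|_B)$, using \eqref{semigroup}, \eqref{g-lip} and \eqref{F-lip}. With Lemma~\ref{lem-reg}, this gives a regular solution $v$ such that $\nabla v\in L^\infty(0,T;L^2)$ and $v(t)-v_0\to0$ in $B$ as $t\to0$.

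Every solution that Theorem~\ref{thm-dense} associates with $v$ and $m^0$ has the required properties. Suppose that $m_1,\dots,m_k$ are such solutions. In $L^2(\Omega)$ we have $m_i(t)\to m^0$ and $v(t)\to v_0\neq m^0$. So there is $t_0>0$ with $m_i(t_0)\neq v(t_0)$ for all $i$. Applying the theorem again, with
\[
\ve<\min\Big(t_0,\ \min_i\|m_i(t_0)-v(t_0)\|_{L^\infty}\Big),
\]
we obtain a solution different from $m_1,\dots,m_k$.
\end{proof}

\section{Appendix}

When $\alpha=1$ the equation makes sense for any target, and the symmetry of the sphere is no longer needed. Let $\MM$ be a closed connected Riemannian manifold of positive dimension, isometrically embedded in $\R^n$. Let $\Pi\in C_c^\infty(\R^n;\R^n)$ agree with the nearest-point projection near $\MM$. The harmonic map heat flow is
\begin{equation}\label{HM}
\partial_tu=\Delta u-\sum_kD^2\Pi(u)(\partial_ku,\partial_ku).
\end{equation}
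Here we call a solution regular if all its derivatives are bounded.

\begin{thm}
Theorems~\ref{thm-exist} and \ref{thm-dense} hold for \eqref{HM}, with $\S^2$ replaced by $\MM$ and with $C_*$ depending only on $N$ and $\MM$.
\end{thm}

\begin{proof}
Constants may now depend on $\MM$. Rescaling the target does not change the flow, so we assume that $\MM$ has diameter $\pi$. A solution of \eqref{HM} with bounded derivatives that starts in $\MM$ stays there, because $|u-\Pi(u)|^2$ is a subsolution of the heat equation as long as $u$ is near $\MM$.

If $v$ is a regular solution, then $\zeta=u-v$ solves an equation of the form \eqref{eq-frame}, with $\mu=1$ and
\[
g=-\sum_kD^2\Pi(v+\zeta)(\partial_k\zeta,\partial_k\zeta).
\]
The term $F$ is affine in $\nabla\zeta$ and vanishes for $(\zeta,\nabla\zeta)=(0,0)$. The bounds \eqref{g-lip} and \eqref{F-lip} hold. Lemma~\ref{lem-reg} is thus unchanged, and so is Lemma~\ref{lem-small}, with $v\equiv Q$.

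In Proposition~\ref{prop-step}, let $\xi$ be a compactly supported smooth vector field along $v(0)$, and take
\[
\Gamma(x,t)=\exp_{v(x,0)}\big(e^{-t/\ell^2}\cos(x_1/\ell)\,\xi(x)\big)-v(x,0).
\]
This function satisfies \eqref{Gamma}. When $v(x,0)$ and $\xi(x)$ are frozen, $v(x,0)+\Gamma$ is a geodesic composed with a solution of the heat equation, so it solves \eqref{HM}. The terms of order $\ell^{-2}$ in the error $R$ therefore cancel, up to the effect of replacing $v(x,t)$ by $v(x,0)$ in $g$. This effect is at most $Mt\ell^{-2}E^2\mathbf 1_K\leq ME\mathbf 1_K$. Hence \eqref{error} holds, and the contraction argument gives a regular solution $v'=v+\Gamma+w$ satisfying \eqref{step-bound}. Its datum is $\exp_{v(x,0)}(\cos(x_1/\ell)\,\xi(x))$.

In Lemma~\ref{lem-walk}, take $\xi^*=\theta\pi^{-1}d\,\nu\,\mathbf 1_{\{|x|<L\}}$. Here $\nu(x)$ is a measurable choice of the unit initial velocity of a minimizing geodesic from $v(x,0)$ to $m^0(x)$; it exists by the measurable selection theorem. With $s=|\xi^*|\cos z$, the point $\exp_{v(x,0)}(\xi^*\cos z)$ is at distance at most $d-s\in[0,2\pi]$ from $m^0(x)$. This gives \eqref{concave}, and the rest of the proof of the lemma is the same.

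Section~\ref{sec-proofs} now applies, with differences of maps in place of stereographic coordinates.
\end{proof}

\end{document}
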